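\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{\textit{Step #1.}}\ }

\title[Absence of Floquet eigenstates]{Absence of Floquet eigenstates for hydrogen in periodic fields of arbitrary polarisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

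\begin{abstract}
We prove that a hydrogen atom in a non-zero time-periodic electric field of mean zero has no Floquet bound states, whatever the amplitude, the frequency and the polarisation. The field need only be continuous, with a zero set which in each period consists of at most one interval and countably many points. Circular polarisation, non-planar and non-analytic fields, pulse trains and threshold quasi-energies are all included. As a consequence the atom ionises completely. The proof uses a positive commutator to derive explicit recursive bounds on an eigenstate, which show that it is an analytic vector for rotations with a precise radius. At a corner of the convex hull of the quiver orbit this much analyticity forces the eigenstate to vanish.
\end{abstract}
\maketitle

\section{Introduction and main results}

The subject of this paper is the point spectrum of the monodromy operator of
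\begin{equation}\label{eq:h}
h(t)=-\Delta-\frac{Z}{|x|}+\cE(t)\cdot x\quad\text{on }L^2(\R^3),\qquad Z>0,
\end{equation}
where the electric field $\cE$ is periodic with mean zero. An eigenvector describes an electron which stays with the nucleus forever. It has long been expected that there is none. We prove this without any restriction on the size, the frequency or the polarisation of the field.

Earlier work on the question is of two kinds. The first keeps the physical Hamiltonian. Yajima \cite{Y82} and Graffi and Yajima \cite{GY} used complex scaling to show that a weak monochromatic field turns eigenvalues into resonances. Whether a resonance leaves the real axis then depends on the non-vanishing of a coefficient in a perturbation series. For fields of any size, M\o ller and Skibsted \cite{MS} proved a Mourre estimate, the absence of singular continuous spectrum and the exponential decay of non-threshold eigenstates. Further regularity of eigenstates was obtained in \cite{FMS}. These papers leave open whether eigenstates exist. Fields of non-zero mean behave like static ones and pose a different problem, see \cite{Mo}.

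The second kind proves ionisation at any amplitude, but changes the model. Costin, Lebowitz and Stucchio \cite{CLS} treat a one-dimensional point interaction in a dipole field given by a trigonometric polynomial. Costin, Lebowitz and Tanveer \cite{CLT} keep the Coulomb potential, but replace $\cE(t)\cdot x$ by a radial forcing of compact support; their introduction describes the state of the problem for \eqref{eq:h}. These two papers are the closest to ours. That something has to be proved is shown by \cite{CCLR}, where certain periodic forcings of a point interaction fail to ionise. Moreover, for circular polarisation the Hamiltonian \eqref{eq:h} has extremely long-lived states, both at high frequency \cite{PG} and in the Rydberg regime \cite{BKE,BDZ}. An analogue of the first effect was recently observed \cite{DW}.

Our starting point is the method of M\o ller and Westrich \cite{MW}, itself an abstract version of the argument of Froese and Herbst \cite{FH}. They insert bounded regularisations of a weight into a virial identity, and a positive commutator allows the regularisation to be removed. What remains is an explicit recursive inequality. It is closed by an ansatz and shows that the eigenstate is an analytic vector. We do not use their abstract theorem, but we follow this scheme twice, with the generator of dilations as conjugate operator. The first application gives exponential decay, also at thresholds. In the second, the $k^{th}$ power of the distance is attached to the angular momenta $\geq k$. This gives analyticity under rotations all the way to the complex singularities of the potential, with a bound at the boundary.

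The other ingredient is a representation of the propagator as a superposition of Gaussians centred in the convex hull of the orbit of the nucleus. It shows that the eigenstate, rotated about the nucleus by a complex angle, is a function of exponential type. At a corner of the convex hull, the forward and the backward evolution control this function in opposite sectors. Together with the boundary bound, this leaves only the zero function.

Several tools are borrowed. The functional behind our virial identity goes back to Kato \cite{Ka}, and the corresponding estimate for pure powers is in \cite[Sect.~14.7]{Ho}. The use of an attractive tail at zero energy is as in \cite{FS}. Writing the Coulomb potential as an integral of Gaussians is a standard device of quantum chemistry, and summing a Dyson series in a space of measures is in the spirit of \cite{AH}. Phragm\'en--Lindel\"of arguments were used to exclude eigenvalues by Balslev \cite{Ba} and Simon \cite{Si}, and for Floquet operators in \cite{CLS}.

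\subsection{The moving frame}

\begin{condition}\label{cond}
The field $\cE\colon\R\to\R^3$ is continuous, $T$-periodic, of mean zero and not identically zero. Its zero set in $\R/T\Z$ consists of at most one interval and at most countably many further points.
\end{condition}

Let $c$ be a periodic solution of $\ddot c=2\cE$, and set
\[
(S(t)f)(x):=\exp\Big(-\tfrac i2\dot c(t)\cdot x-\tfrac i4\int_0^t|\dot c|^2\Big)f(x+c(t)).
\]
This is the Kramers--Henneberger transformation. A computation shows that $S(t)\psi(t)$ solves the Schr\"odinger equation for $h(t)$ if and only if
\begin{equation}\label{eq:KH}
(i\partial_t+\Delta)\psi=V\psi,\qquad V(t,y):=-\frac{Z}{|y-c(t)|}.
\end{equation}
By \cite{Y87}, for $f\in L^2$ the equation
\begin{equation}\label{eq:duhamel}
u(t)=e^{i(t-t')\Delta}f-i\int_{t'}^te^{i(t-s)\Delta}V(s)u(s)\,ds
\end{equation}
has a unique solution $u(t)=U(t,t')f$ in $C(\R;L^2)\cap L^{8/3}_{\rm loc}(\R;L^4)$, and $U$ is a strongly continuous unitary propagator. As usual, the propagator of $h(t)$ is defined as $U_h(t,t'):=S(t)U(t,t')S(t')^*$. Up to a phase, $U_h(T,0)$ and $U(T,0)$ are unitarily equivalent.

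When discussing \eqref{eq:KH} we assume only that $c$ is Lipschitz, $T$-periodic and non-constant. We call $c(\R)$ the \emph{orbit}, and we write $K$ for its convex hull and $D$ for its diameter. An \emph{eigenstate} is a function $\psi(t)=U(t,0)\psi_0$, where $\psi_0\in L^2$ and $U(T,0)\psi_0=e^{-i\lambda T}\psi_0$ for some $\lambda\in\R$.

\begin{Def}\label{def:corner}
A point $c(t_0)$ is a \emph{corner} if $\{t\,|\,c(t)=c(t_0)\}$ has measure zero, and there are $R\geq2D$ and linearly independent unit vectors $\nu_1,\nu_2$ such that all other points of the orbit lie in both of the open balls of radius $R$ centred at $c(t_0)-R\nu_1$ and $c(t_0)-R\nu_2$.
\end{Def}

The orbit may well be smooth at a corner. For instance, every point of a uniformly traversed circle in $\R^3$ is one.

\begin{lemma}\label{lem:corner}
If Condition \ref{cond} holds, the orbit has a corner.
\end{lemma}

We postpone the proof to Section \ref{sec:corner}. Given $q\in\R^3$ and a unit vector $e$, we denote by $\Pi_m$ the projection onto angular momentum $m$ about the oriented axis $q+\R e$, and we put $\Pi_{\geq k}:=\sum_{m\geq k}\Pi_m$.

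\begin{theorem}[Analyticity under rotations]\label{thm:reg}
Let $\psi$ be an eigenstate. Suppose that $|c(t)-q|<R$ for almost all $t$ and that $|e\cdot(c(t)-q)|\leq R/2$ for all $t$. Then there is a constant $C$ such that, with $r=|y-q|$,
\begin{equation}\label{eq:reg}
\sup_t\big\|(r/R)^m\,\Pi_m\psi(t)\big\|_{L^2(r\geq R)}\leq Cm^{-5/8},\qquad m\geq2 .
\end{equation}
\end{theorem}

\begin{remark}
Two features of \eqref{eq:reg} are essential. The sphere $r=R$ is allowed to touch the orbit, and the exponent $5/8$ is larger than $1/2$.
\end{remark}

\begin{theorem}[Absence of eigenstates]\label{thm:main}
If the orbit has a corner, then $U(T,0)$ has no eigenvalues. In particular, $U_h(T,0)$ has no eigenvalues for any $Z>0$ and any field satisfying Condition \ref{cond}.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The threshold case $\lambda\in(2\pi/T)\Z$ is included.
\item The assumption on the zeros of $\cE$ enters only through Lemma \ref{lem:corner}. We do not know whether it can be dropped.
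\item The theorem concerns one electron and one nucleus, and it gives no rate of ionisation.
\end{enumerate}
\end{remark}

\section{Applications}

M\o ller and Skibsted \cite{MS} proved that the monodromy operator of particles with Coulomb interactions in a continuous periodic field of mean zero has empty singular continuous spectrum in the centre of mass frame. The two-body case is $U_h(T,0)$. We use this result only in the present section.

\begin{cor}[Complete ionisation]
Assume Condition \ref{cond}. Then $U_h(T,0)$ has purely absolutely continuous spectrum, and for all $f\in L^2(\R^3)$ and $\rho>0$
\[
\lim_{\tau\to\pm\infty}\int_\tau^{\tau+T}\!\!\int_{|x|\leq\rho}|(U_h(t,0)f)(x)|^2\,dx\,dt=0 .
\]
\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{thm:main} and \cite{MS}. Since $c$ is bounded, it suffices to prove the second with $U$ in place of $U_h$. Let $Bf$ be the restriction of $U(\cdot,0)f$ to $[0,T]\times\{|y|\leq\rho\}$. The operator $BB^*$ has the operator-valued kernel $\mathbf 1_{|y|\leq\rho}U(t,t')\mathbf 1_{|y|\leq\rho}$. Its part with $|t-t'|\leq\delta$ has norm at most $2\delta$, and the rest is Hilbert--Schmidt by Proposition \ref{prop:gauss} below. Hence $B$ is compact. By the Riemann--Lebesgue lemma $U(T,0)^nf\to0$ weakly, so $BU(T,0)^nf\to0$ in norm as $n\to\pm\infty$.
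\end{proof}

\subsection*{Examples}

\paragraph{\emph{1. Circular polarisation.}}
Let $\cE(t)=F(\cos\omega t,\sin\omega t,0)$ with $F\neq0$ and $\omega>0$. By rotation covariance $e^{i\omega tL_3}U_h(t,0)$ is a unitary group. Its generator is the Hamiltonian in the rotating frame,
\[
H=-\Delta-\frac Z{|x|}+Fx_1-\omega L_3 .
\]
Since $e^{-iTH}=U_h(T,0)$ for $T=2\pi/\omega$, the operator $H$ is purely absolutely continuous. Thus the Trojan wave packets of \cite{BKE,BDZ} and the stabilised states of \cite{PG} never become true bound states, however $F$ and $\omega$ are tuned.

\medskip
\paragraph{\emph{2. Several colours and pulse trains.}}
Every non-zero real analytic periodic field of mean zero satisfies Condition \ref{cond}. This covers elliptic polarisation, bicircular fields and the non-planar fields of crossed beams. A periodically repeated continuous pulse of mean zero is covered as well, provided the field has at most countably many zeros during the pulse.

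\medskip
\paragraph{\emph{3. Kicks.}}
If each period contains finitely many instantaneous kicks of total momentum zero, then $c$ is piecewise linear. Suppose that no piece is constant. Every point of $\R^3$ has a vertex among its farthest points on the orbit, so some vertex is farthest from all points of a set of positive measure. This vertex is a corner by Step~1 in Section \ref{sec:corner}. Hence $U(T,0)$ has no eigenvalues.

\section{Preliminaries}

We write $\|\cdot\|$ for the norm of $L^2(\R^3)$ and $\|\cdot\|_T$ for that of $L^2([0,T]\times\R^3)$. The letter $C$ denotes constants which may change from line to line.

We begin with the virial identity. Let $r=|y|$ and $s=\log r$. Primes on radial functions denote $d/ds$, which is essentially the generator of dilations.

\begin{lemma}\label{lem:virial}
Let $W>0$ be smooth for $r>0$ and radial. Assume that $p:=W'/W$ satisfies $p>0$ and $p+|p'|+|p''|\leq C(1+r)$. Let $Y$ be a normalised spherical harmonic of degree $\ell$, and let $u=u(r)Y$ and $f=f(r)Y$ satisfy
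\[
(\Delta+E+z/r)u=f\quad\text{for }r>0,
\]
where $E,z\in\R$. Suppose that $Wu$, $Wu/r$, $W\nabla u$ and $Wf$ are in $L^2$. Then $w:=Wr^{1/2}u(r)$ and $g:=Wr^{5/2}f(r)$ satisfy
\begin{gather}
\int\Big(3p|w'|^2+(2pp'-p''+2Er^2+zr)|w|^2\Big)ds\leq\int\frac{|g|^2}{p}\,ds,\label{eq:virial}\\
\int\Big(|w'|^2+\big((\ell+\tfrac12)^2-p^2-Er^2-zr\big)|w|^2\Big)ds=-\Re\int\bar wg\,ds.\label{eq:form}
\end{gather}
\end{lemma}

To return to $\R^3$ one uses, for radial $b\geq0$,
\begin{equation}\label{eq:dict}
\int b|w|^2ds=\int\frac b{r^2}|Wu|^2dy,\qquad\int b|g|^2ds=\int br^2|Wf|^2dy,
\end{equation}
together with $\int\bar wg\,ds=(Wu,Wf)$.

\begin{proof}
The equation for $u$ is equivalent to
\begin{equation}\label{eq:ode}
w''-2pw'+Qw=g,\qquad Q:=p^2-p'-(\ell+\tfrac12)^2+Er^2+zr .
\end{equation}
Consequently
\begin{align*}
\big(|w'|^2+Q|w|^2\big)'&=4p|w'|^2+Q'|w|^2+2\Re\bar w'g,\\
\big(\Re\bar ww'-p|w|^2\big)'&=|w'|^2-(Q+p')|w|^2+\Re\bar wg .
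\end{align*}
By assumption $|w'|^2+(1+r^2)|w|^2$ is integrable. So are $Q'|w|^2$ and the two brackets on the left, and the brackets therefore tend to zero along sequences $s\to\pm\infty$. Integrate both identities, using $2|w'g|\leq p|w'|^2+|g|^2/p$ in the first.
\end{proof}

In our applications the condition on $W\nabla u$ follows from the others by elliptic regularity. Next we turn to the propagator. Let $v$ be the Lipschitz constant of $c$.

\begin{prop}\label{prop:gauss}
Let $t-t'=\pm\tau$ with $\tau>0$. There is a complex measure $\fm$ on the set of parameters
\begin{equation}\label{eq:param}
0<a_0\leq\frac1{4\tau},\qquad a,a'\geq0,\qquad q,q'\in K,\qquad a|q-c(t)|\leq\frac v4,
\end{equation}
of total variation at most $C\tau^{-3/2}e^{2Z^2\tau}$, such that for $f\in L^1\cap L^2$
\begin{gather*}
(U(t,t')f)(y)=\iint e^{\pm i\Phi(y,y')}f(y')\,dy'\,d\fm,\\
\Phi(y,y'):=a_0|y-y'|^2+a|y-q|^2+a'|y'-q'|^2 .
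\end{gather*}
\end{prop}

\begin{proof}
Complex conjugation and time reversal reduce the claim to the case $t>t'$.

\step1 For $t'<t_1<\dots<t_N<t$ and $\mu_1,\dots,\mu_N>0$ consider
\begin{equation}\label{eq:chain}
e^{i(t-t_N)\Delta}e^{i\mu_N|y-c(t_N)|^2}\cdots e^{i(t_2-t_1)\Delta}e^{i\mu_1|y-c(t_1)|^2}e^{i(t_1-t')\Delta}.
\end{equation}
We claim that its kernel is $\gamma e^{i\Phi}$, with a constant $\gamma\in\C$ and parameters obeying \eqref{eq:param}. This holds for the rightmost factor, with $a=a'=0$ and with $t_1$ in the role of $t$. We add the other factors one at a time.

Multiplication by $e^{i\mu|y-c(t)|^2}$ changes $\gamma$ by a phase. It replaces $a$ by $a+\mu$ and $q$ by $(aq+\mu c(t))/(a+\mu)\in K$, and so leaves $a(q-c(t))$ unchanged.

Now apply $e^{i\sigma\Delta}$ with $\sigma>0$, and put $J:=1+4\sigma(a_0+a)$. By the Fresnel integral, $\gamma$ is multiplied by $J^{-3/2}$ and the new phase is
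\[
\frac{a_0|y-y'|^2+a|y-q|^2+4\sigma a_0a|y'-q|^2}J+a'|y'-q'|^2 .
\]
Up to a real constant, the last two squares combine into one with centre in $K$. Moreover $J/a_0\geq1/a_0+4\sigma$ and
\[
\frac aJ|q-c(t+\sigma)|\leq\frac{v/4+a\sigma v}{1+4\sigma a}=\frac v4 .
\]
This proves the claim.

\step2 The numbers $J$ do not depend on $c$, and the same numbers appear if $e^{i\sigma\Delta}$ is replaced by $e^{\sigma\Delta}$ and $e^{i\mu|y-c|^2}$ by $e^{-\mu|y|^2}$. Thus $|\gamma|$ is the value at $y=y'=0$ of the kernel of the product so obtained. Since $|y|^{-1}=\int_0^\infty e^{-\mu|y|^2}(\pi\mu)^{-1/2}d\mu$, we get
\[
\int|\gamma|\prod_{j=1}^N\frac{d\mu_j\,dt_j}{\sqrt{\pi\mu_j}}=H_N(\tau,0).
\]
Here $H_0(\tau,y)$ is the heat kernel and
\[
H_{N+1}(\tau,y):=\int_0^\tau\!\!\int H_0(\tau-s,y-x)|x|^{-1}H_N(s,x)\,dx\,ds .
\]
With $\sigma=s(\tau-s)/\tau$ we have $H_0(\tau-s,y-x)H_0(s,x)=H_0(\tau,y)H_0(\sigma,x-sy/\tau)$, and also $e^{\sigma\Delta}|x|^{-1}\leq(\pi\sigma)^{-1/2}$. Induction and the Beta integral give
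\[
H_N(\tau,y)\leq\frac{\sqrt\pi\,\tau^{N/2}}{\Gamma(\frac{N+1}2)}H_0(\tau,y).
\]
Hence $\sum_NZ^NH_N(\tau,0)\leq C\tau^{-3/2}e^{2Z^2\tau}$.

\step3 For $\epsilon>0$ the potential
\[
V_\epsilon:=\frac{-Z}{(|y-c(t)|^2+i\epsilon)^{1/2}}=-Z\int_0^\infty e^{i\mu|y-c(t)|^2}e^{-\epsilon\mu}\frac{d\mu}{\sqrt{i\pi\mu}}
\]
is bounded. Its propagator $U_\epsilon$ is given by the Dyson series, which is a sum of integrals of the operators \eqref{eq:chain}. By Step~2 and dominated convergence, the kernel of $U_\epsilon(t,t')$ converges boundedly as $\epsilon\to0$ to a kernel of the asserted form.

It remains to see that $U_\epsilon\to U$ strongly. On a short interval $I$, equation \eqref{eq:duhamel} is solved by contraction in $C(I;L^2)\cap L^{8/3}(I;L^4)$. This uses only the Strichartz estimates and the norm of $V$ in $L^\infty(I;L^2+L^\infty)$. It works for complex potentials, and the solution depends continuously on the potential in this norm. Since $\sup_t\|V_\epsilon(t)-V(t)\|\to0$, the proof is complete.
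\end{proof}

\section{Exponential decay of eigenstates}

From now on $\psi$ is an eigenstate. We expand it as
\[
\psi(t)=\sum_{n\in\Z}e^{-iE_nt}\psi^{(n)},\qquad E_n:=\lambda+2\pi n/T,
\]
and use the same notation for other functions with this quasi-periodicity. Let $\kappa^2>0$ be the smallest of the numbers $|E_n|$ with $E_n<0$. Away from thresholds, exponential decay is known from \cite{MS}. The following proof covers all $\lambda$.

\begin{prop}\label{prop:decay}
There is an $\alpha>0$ with $2\alpha^2\leq\kappa^2$ such that $\|e^{2\alpha r}\psi\|_T$ and $\|e^{2\alpha r}V\psi\|_T$ are finite. Moreover, $\psi$ is bounded on $\R\times\R^3$ and each $\psi(t)$ is continuous.
\end{prop}

\begin{proof}
Let $r_0:=2\max|c|+2$. Choose a smooth radial $\chi$ with $\chi=0$ for $r\leq r_0$ and $\chi=1$ for $r\geq2r_0$. Then $u:=\chi\psi$ satisfies
\[
(\Delta+E_n+Z/r)u^{(n)}=f_n:=\big((V+Z/r)u\big)^{(n)}+[\Delta,\chi]\psi^{(n)} .
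\]
On the support of $\chi$ we have $|V+Z/r|\leq Cr^{-2}$. Since $V$ is bounded for $r\geq r_0-1$, the interior gradient estimate for $(\Delta+E_n)\psi^{(n)}=(V\psi)^{(n)}$ gives
\begin{equation}\label{eq:cutoff}
\sum_n(1+|E_n|)^{-1}\|[\Delta,\chi]\psi^{(n)}\|^2<\infty .
\end{equation}

\step1 For $N\geq1$ and $0<\epsilon\leq1$ we regularise $r^N$ by the bounded weight
\[
W:=r^N(1+\epsilon\sqrt r)^{-2N},\qquad p=\frac N{1+\epsilon\sqrt r}.
\]
Then $|2pp'-p''|\leq N^2$, and $1/p\leq2\sqrt r$ for $r\geq1$. We apply Lemma \ref{lem:virial} with $z=Z$ and sum over spherical harmonics. For $E_n\geq0$, \eqref{eq:virial} gives
\begin{equation}\label{eq:open}
\int\Big(2E_n+\frac Zr-\frac{N^2}{r^2}\Big)|Wu^{(n)}|^2dy\leq2\|r^{5/4}Wf_n\|^2 .
\end{equation}
For $E_n<0$, \eqref{eq:form} gives
\begin{equation}\label{eq:closed}
\int\Big(\frac{|E_n|}2-\frac Zr-\frac{N^2}{r^2}\Big)|Wu^{(n)}|^2dy\leq\frac{\|Wf_n\|^2}{2|E_n|}.
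\end{equation}
Recall that $Z>0$, and that $|E_n|\geq\kappa^2$ in \eqref{eq:closed}. Outside the radius $r_1:=CN^2$ the negative terms are at most half of the positive ones, and inside it $W\leq r_1^N$. In both cases, therefore,
\[
\|r^{-1/2}Wu^{(n)}\|^2\leq\frac{C\|r^{5/4}Wf_n\|^2}{1+|E_n|}+CN^2r_1^{2N}\|u^{(n)}\|^2,
\]
with $C$ independent of $n$, $N$ and $\epsilon$. Summing over $n$ and using \eqref{eq:cutoff}, we find
\[
\|r^{-1/2}Wu\|_T^2\leq C\|r^{-3/4}Wu\|_T^2+(Cr_1)^{2N}.
\]
Outside a fixed ball the first term on the right is absorbed by the left-hand side, and inside that ball it is at most $C^{2N}$. Hence
\begin{equation}\label{eq:moments}
\|r^{-1/2}Wu\|_T\leq(Cr_1)^N .
\end{equation}
Monotone convergence as $\epsilon\to0$ shows that $\|r^Nu\|_T<\infty$ for all $N$.

\step2 Lemma \ref{lem:virial} now applies with $\epsilon=0$. Then $p$ is constant, so the term $N^2/r^2$ is absent from \eqref{eq:open}, and \eqref{eq:moments} holds with $r_1=CN$. This means $\|r^{N-1/2}u\|_T\leq C^NN!$. Summing the exponential series, we obtain $\|e^{2\alpha r}\psi\|_T<\infty$ for small $\alpha$.

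In particular there is a time $t_1$ with
\begin{equation}\label{eq:t1}
e^{\alpha r}\psi(t_1)\in L^1 .
\end{equation}
For any $t$ choose $t'\in t_1+T\Z$ with $1\leq t-t'\leq1+T$. Proposition \ref{prop:gauss} shows that $\psi(t)=U(t,t')\psi(t')$ is continuous, and bounded uniformly in $t$. Since $V(t)$ is locally square integrable, uniformly in $t$, the claim on $V\psi$ follows.
\end{proof}

We keep $\alpha$ and $t_1$ fixed for the rest of the paper.

\section{Eigenstates as analytic vectors for rotations}

In this section $q$, $e$ and $R$ are as in Theorem \ref{thm:reg}. We use coordinates with origin $q$ and third axis $e$. For $k\geq2$ define the weight $W_k$ by
\[
W_k(R)=1,\qquad W_k'/W_k=p:=\sqrt{k^2+\alpha^2r^2}.
\]
Then $W_k\leq(r/R)^k$ for $r\leq R$. For $r\geq R$ and $0\leq j\leq k-2$ we have
\begin{equation}\label{eq:weights}
(r/R)^k\leq W_k\leq(r/R)^ke^{\alpha r},\qquad W_k\leq(r/R)^jW_{k-j}.
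\end{equation}
Set
\[
N_k(u)^2:=\sup_t\|W_ku(t)\|^2+k\operatorname*{ess\,sup}_{r>0}\;rW_k(r)^2\int_0^T\!\!\int_{S^2}|u(t,r\theta)|^2d\theta\,dt .
\]

\begin{prop}\label{prop:weighted}
Let $k\geq2$. Suppose that $u\in C(\R;L^2)$ satisfies $u(t+T)=e^{-i\lambda T}u(t)$, $u=\Pi_{\geq k}u$ and $(i\partial_t+\Delta)u=f$, and that $\|e^{2\alpha r}u\|_T$ and $\|e^{2\alpha r}f\|_T$ are finite. Then
\[
N_k(u)\leq Ck^{-1/2}\|rW_kf\|_T,
\]
where $C$ depends only on $\alpha$ and $T$.
\end{prop}

\begin{proof}
Consider first one Fourier mode $E=E_n$ and one spherical harmonic. Its degree satisfies $\ell\geq k$. We apply Lemma \ref{lem:virial} with $z=0$ and abbreviate
\[
X:=\int r^2|w|^2ds,\quad Y_0:=\int|w|^2ds,\quad Y_1:=\int|w'|^2ds,\quad G:=\int|g|^2ds .
\]
We have $pp'=\alpha^2r^2$, $p''\leq2\alpha^2r^2/p\leq\alpha^2r^2$ and $(\ell+\frac12)^2-k^2\geq k$. Thus \eqref{eq:virial} and \eqref{eq:form} give
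\[
3kY_1+(2E+\alpha^2)X\leq G/k,\qquad kY_0\leq2(E+\alpha^2)X+G/k .
\]
If $E\geq0$, we insert the first inequality into the second. If $E<0$, then $E\leq-2\alpha^2$, so the second yields $kY_0+|E|X\leq G/k$, and we insert this into the first. In either case
\begin{equation}\label{eq:XY}
\alpha^2X+kY_0+kY_1\leq5G/k .
\end{equation}

Next let $u$ be a finite sum of such components, and regard $w$ and $g$ as functions of $(t,s)$ with values in $L^2(S^2)$. By orthogonality \eqref{eq:XY} remains true when $X,Y_0,Y_1,G$ include an integration over $[0,T]$, and then $G=\|rW_kf\|_T^2$ by \eqref{eq:dict}. The second term of $N_k(u)^2$ is
\[
k\sup_s\int_0^T|w|^2dt\leq k(Y_0+Y_1)\leq5G/k .
\]
For the first term we use \eqref{eq:ode} with $E$ replaced by $i\partial_t$. We take the scalar product with $w$, integrate in $s$ and take imaginary parts. The result is
\[
\Big|\frac d{dt}\|W_ku(t)\|^2\Big|\leq\int\big(4(k+\alpha r)|w||w'|+2|w||g|\big)ds .
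\]
By \eqref{eq:XY}, the integral of the right-hand side over a period is at most $CG/k$, and so is the mean value of $\|W_ku(t)\|^2$. This proves the estimate for finite sums.

For general $u$, the partial sums then form a Cauchy sequence with respect to $N_k$. Their limit is $u$ at every time, because $u$ is continuous in $t$.
\end{proof}

We also need the angular Fourier components of the potential. Write $V=\sum_{j\in\Z}V_j$, where $V_j$ depends on the azimuthal angle $\varphi$ through the factor $e^{ij\varphi}$.

\begin{lemma}\label{lem:Vj}
For $r>R$,
\[
|V_j(t,y)|\leq\frac{\sqrt2\,Z}{\sqrt{(1+|j|)\,r(r-R)}}\Big(\frac{|c(t)|}r\Big)^{|j|}.
\]
\end{lemma}

\begin{proof}
Let $(\varrho,\varphi,y_3)$ and $(\varrho_c,\varphi_c,c_3)$ be the cylindrical coordinates of $y$ and $c=c(t)$. Put
\[
d_\pm^2:=(\varrho\pm\varrho_c)^2+(y_3-c_3)^2 .
\]
Then $d_-\geq r-|c|\geq r-R$ and $d_+\geq r-|c_3|\geq r/2$. Define $d>0$ and $0\leq\eta<1$ by $d_\pm=d(1\pm\eta)$, so that $|y-c|=d\,|1-\eta e^{i(\varphi-\varphi_c)}|$. If $\eta\neq0$, then
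\[
\eta+\frac1\eta=2+\frac{d_-^2}{\varrho\varrho_c}\geq2+\frac{(r-|c|)^2}{r|c|}=\frac{|c|}r+\frac r{|c|}.
\]
Hence $\eta\leq|c|/r$. The Taylor coefficients $\gamma_l$ of $(1-x)^{-1/2}$ are positive, decreasing and at most $(1+l)^{-1/2}$. Therefore
\[
|V_j|=\frac Zd\sum_{l\geq0}\gamma_l\gamma_{l+|j|}\eta^{2l+|j|}\leq\frac{Z\gamma_{|j|}\eta^{|j|}}{d\sqrt{1-\eta^2}}=\frac{Z\gamma_{|j|}\eta^{|j|}}{\sqrt{d_+d_-}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Put $N_k:=N_k(\Pi_{\geq k}\psi)$. By Propositions \ref{prop:decay} and \ref{prop:weighted},
\begin{equation}\label{eq:start}
N_k\leq Ck^{-1/2}\|rW_k\Pi_{\geq k}V\psi\|_T<\infty .
\end{equation}
Since $|c(t)|<R$ almost everywhere,
\[
\epsilon_j:=\Big(\int_0^T(|c(t)|/R)^{2j}dt\Big)^{1/2}\longrightarrow0\quad\text{as }j\to\infty .
\]
In the first step we turn \eqref{eq:start} into a recursive inequality. In the second we solve it.

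\step1 We split $\R^3$ into three regions, whose indicator functions commute with $\Pi_{\geq k}$:
\[
\mathrm I:\ r\leq R+R/k,\qquad\mathrm{II}:\ R+R/k<r\leq2R,\qquad\mathrm{III}:\ r>2R .
\]
In region I we have $W_k\leq C(r/R)^k$, so $\|W_k\|_{L^8(\mathrm I)}\leq Ck^{-1/8}$. The function $\psi$ is bounded, and $V(t)$ is bounded in $L^{8/3}(\mathrm I)$. By H\"older's inequality, region I contributes at most $Ck^{-1/8}$ to the norm in \eqref{eq:start}.

In the other two regions we write
\[
\Pi_{\geq k}V\psi=\sum_{j\leq0}V_j\Pi_{\geq k-j}\psi+\sum_{j=1}^{k-2}V_j\Pi_{\geq k-j}\psi+\Pi_{\geq k}\tilde V\psi,\qquad\tilde V:=\sum_{j\geq k-1}V_j .
\]
In the two sums we use the first term of the relevant $N_i^2$ in region III, and its second term in region II.

For $j\leq0$, the $L^2$ norm of $\Pi_{\geq k-j}\psi$ on each sphere is at most that of $\Pi_{\geq k}\psi$. By Lemma \ref{lem:Vj}, $\sum_{j\leq0}\sup_{|y|=r}|V_j|\leq C/(r-R)$. Since $\int_{\mathrm{II}}(r-R)^{-2}dr\leq k/R$, the first sum contributes at most $CN_k$.

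For $1\leq j\leq k-2$, Lemma \ref{lem:Vj} and \eqref{eq:weights} give
\[
rW_k|V_j|\leq Cj^{-1/2}\Big(\frac{|c(t)|}R\Big)^j\Big(\frac r{r-R}\Big)^{1/2}W_{k-j}.
\]
So this term contributes at most $Cj^{-1/2}\epsilon_jN_{k-j}$ in region III. Since $\int_{\mathrm{II}}(r-R)^{-1}dr=\log k$, it contributes at most $Cj^{-1/2}(\log k/(k-j))^{1/2}N_{k-j}$ in region II.

It remains to treat $\tilde V\psi$. In region III we have $rW_k|\tilde V|\leq Ck^{-1/2}re^{\alpha r}$, which gives a contribution $Ck^{-1/2}$. In region II we use that $\tilde V=\Pi_{\geq k-1}V$ involves only the degrees $\ell\geq k-1$ of the Legendre expansion of $V$. Thus
\[
\int_{S^2}|\tilde V(t,r\theta)|^2d\theta\leq\sum_{\ell\geq k-1}\frac{4\pi Z^2}{2\ell+1}\frac{R^{2\ell}}{r^{2\ell+2}}\leq\frac{C(R/r)^{2k}}{k(r-R)}.
\]
As $\psi$ is bounded, the contribution is at most $C(\log k/k)^{1/2}$. Altogether, for some $C_0$ independent of $k$,
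\begin{equation}\label{eq:recursion}
N_k\leq\frac{C_0}{\sqrt k}\bigg(k^{-1/8}+N_k+\sum_{j=1}^{k-2}\frac1{\sqrt j}\Big(\epsilon_j+\sqrt{\frac{\log k}{k-j}}\,\Big)N_{k-j}\bigg).
\end{equation}

\step2 We make the ansatz $N_i\leq Mi^{-5/8}$ for $2\leq i<k$. The sum in \eqref{eq:recursion} is then at most $M\delta_kk^{-1/8}$, where
\[
\delta_k:=k^{1/8}\sum_{j=1}^{k-2}j^{-1/2}\Big(\epsilon_j(k-j)^{-5/8}+\sqrt{\log k}\,(k-j)^{-9/8}\Big).
\]
We have
\[
\sum_jj^{-1/2}(k-j)^{-5/8}\leq Ck^{-1/8},\qquad\sum_jj^{-1/2}(k-j)^{-9/8}\leq Ck^{-1/2}.
\]
Any fixed number of initial terms of the first sum is $O(k^{-5/8})$, and $\epsilon_j\to0$. Hence $\delta_k\to0$.

Choose $k_0$ such that $C_0k^{-1/2}\leq\frac12$ and $C_0\delta_k\leq\frac14$ for $k\geq k_0$. Then choose $M\geq4C_0$ such that the ansatz holds for $i\leq k_0$. For $k>k_0$, \eqref{eq:recursion} gives $N_k\leq2C_0(1+M\delta_k)k^{-5/8}\leq Mk^{-5/8}$. By induction,
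\begin{equation}\label{eq:Nk}
N_k\leq Mk^{-5/8},\qquad k\geq2 .
\end{equation}
In view of \eqref{eq:weights}, this implies \eqref{eq:reg}.
\end{proof}

\begin{cor}\label{cor:moments}
There is a constant $C$ such that for all $q\in K$, all unit vectors $e$ and all $m\in\Z$
\[
\int|y-q|^{|m|}\,|\Pi_m\psi(t_1,y)|\,dy\leq C^{|m|+1}.
\]
\end{cor}

\begin{proof}
For $|m|\leq1$ this follows from \eqref{eq:t1}. Reversing $e$ reverses the sign of $m$, so let $m\geq2$. We take $R=2D$. Then $\epsilon_j\leq\sqrt T\,2^{-j}$, and all constants in the preceding proof are uniform in $q\in K$ and $e$. This includes the bounds \eqref{eq:start} for $k\leq k_0$. The region $r\leq R$ contributes at most $CR^m$ to the integral. For $r\geq r_m:=\max(R,(m+2)/\alpha)$ we have $p\geq m+2$, and so
\[
W_m\geq(r/R)^m\max(1,r/r_m)^2\quad\text{for }r\geq R .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:Nk}, the region $r\geq R$ contributes at most $CR^mr_m^{3/2}$.
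\end{proof}

\section{Absence of eigenstates}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c(t_0)$ be a corner. We choose coordinates such that $c(t_0)=0$ and
\[
\nu_i=(\cos\beta_i,\sin\beta_i,0),\qquad0<|\beta_2-\beta_1|<\pi .
\]
Note that $\nu_i\cdot q\leq0$ for all $q\in K$. For $\varrho>0$, $h\in\R$ and $\zeta\in\C\setminus\{0\}$, let $y(\zeta;\varrho,h)\in\C^3$ be the point with
\[
y_1+iy_2=\varrho\zeta,\qquad y_1-iy_2=\varrho/\zeta,\qquad y_3=h .
\]
For $|\zeta|=1$ these are cylindrical coordinates. The dot product on $\C^3$ is taken to be bilinear, so $y\cdot y=\varrho^2+h^2$ for all $\zeta$.

The proof has three steps. We first continue $\zeta\mapsto\psi(t_0,y(\zeta;\varrho,h))$ from the unit circle and show that it has order at most $1/2$ at infinity. We then use Theorem \ref{thm:reg} to show that it tends to zero along two rays. The last step combines the two facts.

\step1 Let $t'\in t_1+T\Z$ with $t_0-t'=\pm\tau$ and $\tau\geq1$. Up to a phase, $\psi(t_0)$ equals $U(t_0,t')\psi(t_1)$, and we apply Proposition \ref{prop:gauss}. Put $a'':=a_0+a'$ and $q'':=a'q'/a''$. Then $q''\in K$, because $0\in K$. With $y'=q''+x$ the phase becomes, up to a real constant,
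\begin{gather*}
\Phi=A\,y\cdot y+2b\cdot y-2a_0\,y\cdot x+a''|x|^2,\\
A:=a_0+a,\qquad b:=-a_0q''-aq .
\end{gather*}
By \eqref{eq:param},
\begin{equation}\label{eq:b}
|b|\leq(D+v)/4,\qquad b\cdot\nu_1\geq0,\qquad b\cdot\nu_2\geq0 .
\end{equation}
Absorbing the constant phases into $\fm$, we obtain for real $y$
\begin{equation}\label{eq:rep}
\begin{gathered}
\psi(t_0,y)=\int e^{\pm i(A\,y\cdot y+2b\cdot y)}\,\Psi(y)\,d\fm,\\
\Psi(y):=\int e^{\pm i(a''|x|^2-2a_0y\cdot x)}\psi(t_1,q''+x)\,dx .
\end{gathered}
\end{equation}

The $m^{th}$ Fourier coefficient of $\Psi(y(e^{i\varphi};\varrho,h))$ involves only $\Pi_m\psi(t_1)$, taken about the vertical axis through $q''$. The angular integration in $x$ produces the Bessel function $J_m(2a_0\varrho|x_\perp|)$, where $x_\perp=(x_1,x_2)$. For real $\xi$ one has $|J_m(2\xi)|\leq|\xi|^{|m|}/|m|!$. By Corollary \ref{cor:moments}, the coefficient is therefore at most $C(Ca_0\varrho)^{|m|}/|m|!$ in modulus. Hence $\Psi(y(\zeta;\varrho,h))$ extends holomorphically to $\zeta\neq0$, with the bound
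\[
C\exp\big(C\varrho\max(|\zeta|,|\zeta|^{-1})/\tau\big).
\]

Inserting this into \eqref{eq:rep}, we get a continuous function $g(\zeta;\varrho,h)$ which is holomorphic in $\zeta\neq0$ and equals $\psi(t_0,y(\zeta;\varrho,h))$ for $|\zeta|=1$. By the identity theorem it depends neither on $\tau$ nor on the sign. Fix a continuous function $\chi$ with compact support in $\{\varrho>0\}$, say in $\{\varrho\geq\varrho_0\}$ with $\varrho_0>0$, and set
\[
G(\zeta):=\iint g(\zeta;\varrho,h)\chi(\varrho,h)\,d\varrho\,dh .
\]
For $\zeta=|\zeta|e^{i\beta}$ with $|\zeta|\geq1$, and $(\varrho,h)$ in the support of $\chi$,
\[
|e^{\pm2ib\cdot y}|\leq C\exp\big(\mp\varrho|\zeta|(b_1\sin\beta-b_2\cos\beta)\big).
\]
Taking $\tau$ fixed, we see that $|G(\zeta)|\leq Ce^{C|\zeta|}$ for $|\zeta|\geq1$.

On the rays $\beta=\beta_i\pm\pi/2$ the exponent equals $-\varrho|\zeta|\,b\cdot\nu_i$, which is non-positive by \eqref{eq:b}. Here the upper sign uses the evolution from the past, and the lower sign the evolution from the future. On these four rays
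\[
|G(\zeta)|\leq C\exp\big(2Z^2\tau+C|\zeta|/\tau\big).
\]
We may choose $\tau$ between $|\zeta|^{1/2}$ and $|\zeta|^{1/2}+T$, and obtain there
\begin{equation}\label{eq:half}
|G(\zeta)|\leq Ce^{C|\zeta|^{1/2}} .
\end{equation}

We use the Phragm\'en--Lindel\"of theorem in the following form. Consider the part $|\zeta|\geq1$ of a closed sector of opening $\vartheta$. If a holomorphic function is $O(e^{C|\zeta|^\gamma})$ there, with $\gamma\vartheta<\pi$, and is bounded on the boundary, then it is bounded. The four rays cut the plane into sectors of opening less than $\pi$. In the sector with bisector $\beta$ we apply the theorem to $G(\zeta)\exp(-C'(e^{-i\beta}\zeta)^{1/2})$, with $C'$ large. It follows that \eqref{eq:half} holds for all $|\zeta|\geq1$.

\step2 We claim that
\begin{equation}\label{eq:rays}
G(\zeta)\to0\quad\text{as }\zeta\to\infty\text{ with }\arg\zeta=\beta_i,\qquad i=1,2 .
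\end{equation}
After a rotation about the third axis we may assume that $\beta_i=0$, so that $\zeta>1$ is real. By Definition \ref{def:corner}, Theorem \ref{thm:reg} applies with $q=(-R,0,0)$ and $e=(0,0,1)$. Expand about this axis,
\[
\psi\big(t_0,q+y(e^{i\varphi};\rho,h)\big)=\sum_m\psi_m(\rho,h)e^{im\varphi},\qquad r:=\sqrt{\rho^2+h^2}.
\]
Then
\begin{equation}\label{eq:coeff}
\iint_{r\geq R}(r/R)^{2m}|\psi_m|^2\rho\,d\rho\,dh\leq Cm^{-5/4},\qquad m\geq2 .
\end{equation}
The complex rotations about the two axes are related by
\begin{gather*}
y(\zeta;\varrho,h)=q+y(\sigma;\rho,h),\\
\rho^2:=(R+\varrho\zeta)(R+\varrho/\zeta),\qquad\sigma:=\frac\rho{R+\varrho/\zeta}.
\end{gather*}
Observe that $\rho$ is real and that
\begin{equation}\label{eq:sigma}
1<\sigma\leq\frac rR\Big(1+\frac\varrho{R\zeta}\Big)^{-1}.
\end{equation}
We first show that the two continuations agree, that is, for almost all $(\varrho,h)$,
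\begin{equation}\label{eq:ident}
g(\zeta;\varrho,h)=\sum_m\psi_m(\rho,h)\sigma^m .
\end{equation}

The bounds \eqref{eq:coeff} are summable. So for almost all $(\rho,h)$ with $r>R$, the series $\sum_{m\geq0}\psi_mz^m$ converges for $|z|<r/R$. The remaining part $\sum_{m<0}\psi_mz^m$ is then the exterior Poisson integral of a continuous function. Thus $L(z):=\sum_m\psi_mz^m$ is holomorphic in $1<|z|<r/R$, and it extends continuously to $|z|=1$ with the values $\psi(t_0,q+y(z;\rho,h))$.

Now take the upper sign in \eqref{eq:rep}. Given $\Lambda>0$, choose $\tau\geq\Lambda/(2\alpha)$. By \eqref{eq:t1}, the integrand is holomorphic for $|y|<\Lambda$ and uniformly bounded on
\[
\Omega:=\{y\in\C^3\,|\,|y|<\Lambda,\ \Im(y\cdot y)\geq0\}.
\]
So \eqref{eq:rep} defines a continuous extension $F$ of $\psi(t_0)$ to $\Omega$, and $F$ is holomorphic along every holomorphic curve in $\Omega$. We use two such curves, taking $\Lambda$ large enough to accommodate both.

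The first is $z\mapsto y(z;\varrho,h)$ for $\frac12<|z|<2\zeta$. It shows that $F(y(\zeta;\varrho,h))=g(\zeta;\varrho,h)$. The second is $z\mapsto q+y(z;\rho,h)$, along which
\[
y\cdot y=r^2+R^2-R\rho(z+1/z).
\]
It maps the half-annulus $\{1\leq|z|<r/R,\ \Im z\leq0\}$ into $\Omega$. There $F(q+y(z;\rho,h))-L(z)$ is continuous, holomorphic in the interior, and zero on the arc $|z|=1$. By the reflection principle it vanishes identically. Setting $z=\sigma$ proves \eqref{eq:ident}.

We integrate \eqref{eq:ident} against $\chi$ and apply the Cauchy--Schwarz inequality to each term. For fixed $\zeta$ we have $d\varrho\leq2(R\zeta)^{-1}\rho\,d\rho$. By \eqref{eq:coeff} and \eqref{eq:sigma}, the terms with $m\geq2$ contribute at most
\[
C\zeta^{-1/2}\sum_{m\geq2}m^{-5/8}\Big(1+\frac{\varrho_0}{R\zeta}\Big)^{-m}\leq C\zeta^{-1/8}.
\]
For large $\zeta$ we have $2\leq\sigma\leq C\zeta^{1/2}$ and $r^2\geq R\varrho_0\zeta$ on the support of $\chi$. So the terms with $m\leq1$ contribute at most $C\|\psi(t_0)\|_{L^2(r^2\geq R\varrho_0\zeta)}$, which also tends to zero. This proves \eqref{eq:rays}.

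\step3 The two rays in \eqref{eq:rays} are distinct, so they cut the plane into two sectors of opening less than $2\pi$. By \eqref{eq:half} and the Phragm\'en--Lindel\"of theorem, $G$ is bounded for $|\zeta|\geq1$. Its singularity at infinity is therefore removable, and $G(\infty)=0$ by \eqref{eq:rays}. Hence all Laurent coefficients of $G$ with index $m\geq0$ vanish.

Since $\chi$ was arbitrary, $\psi(t_0)$ has no component of angular momentum $m\geq0$ about the third axis. The same argument in the coordinates $(y_1,-y_2,-y_3)$ excludes the components with $m\leq0$. So $\psi(t_0)=0$, and $\psi=0$ by unitarity. The statement on $U_h(T,0)$ follows from Lemma \ref{lem:corner}.
\end{proof}

\section{Existence of a corner}\label{sec:corner}

For a point $x$ of the orbit, let $\mathcal Q(x)$ be the set of $q\in\R^3$ from which $x$ is a farthest point, that is, $|c(t)-q|\leq|x-q|$ for all $t$. By compactness these sets cover $\R^3$.

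\begin{proof}[Proof of Lemma \ref{lem:corner}]
\leavevmode
\step1 Let $q\in\mathcal Q(x)$ and $q_\theta:=x+\theta(q-x)$ with $\theta>1$. Expanding the squares, we find
\begin{equation}\label{eq:enlarge}
|c(t)-q_\theta|^2-|x-q_\theta|^2\leq-(\theta-1)|c(t)-x|^2 .
\end{equation}
So every larger ball tangent at $x$ contains the rest of the orbit in its interior. Consequently $x$ is a corner as soon as $c^{-1}(x)$ has measure zero and $\mathcal Q(x)$ is not contained in a line through $x$. This step does not use Condition \ref{cond}.

\step2 Under Condition \ref{cond}, $c$ is of class $C^2$ and non-constant. A non-isolated zero of $\dot c$ is a zero of $\cE$. Hence, modulo $T$, the zeros of $\dot c$ form a countable set, together with at most one interval on which $c$ is constant. Let $x_*$ be the value of $c$ on this interval, or any point of the orbit if there is no such interval. A time $t$ with $\dot c(t)\neq0$ is isolated in $c^{-1}(c(t))$. It follows that $c^{-1}(x)$ is countable for every $x\neq x_*$.

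Call $x\neq x_*$ \emph{exceptional} if $x=c(t)$ with $\dot c(t)=0$, or if $x=c(t)=c(t')$ with $\dot c(t)$ and $\dot c(t')$ linearly independent. Pairs $(t,t')$ of the second kind are isolated, because $(t,t')\mapsto c(t)-c(t')$ is an immersion at such a pair. So there are at most countably many exceptional points. If one of them is a corner, we are done. Otherwise Step~1 shows that their sets $\mathcal Q(x)$ lie in countably many lines.

\step3 In the latter case choose $q$ outside these lines, and so close to $x_*$ that $q\notin\mathcal Q(x_*)$. Then $q\in\mathcal Q(x)$ for some non-exceptional $x\neq x_*$. The orbit passes through $x$ finitely many times per period. The velocities at these times are non-zero, parallel to each other, and orthogonal to $q-x$. Let $d$ be a unit vector orthogonal to these velocities and to $q-x$. Taylor's formula near the passages, and compactness away from them, give
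\[
|d\cdot(c(t)-x)|\leq C|c(t)-x|^2\quad\text{for all }t .
\]
Together with \eqref{eq:enlarge} for $\theta=2$, this shows that $q_2+\epsilon d\in\mathcal Q(x)$ for small $|\epsilon|$. Thus $\mathcal Q(x)$ is not contained in a line through $x$, and $x$ is a corner.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} S.~Albeverio and R.~H\o egh-Krohn, \emph{Mathematical theory of Feynman path integrals}, Lecture Notes in Math. 523, Springer, 1976.

\bibitem{Ba} E.~Balslev, \emph{Absence of positive eigenvalues of Schr\"odinger operators}, Arch. Rational Mech. Anal. 59 (1975), 343--357.

\bibitem{BKE} I.~Bialynicki-Birula, M.~Kali\'nski and J.~H. Eberly, \emph{Lagrange equilibrium points in celestial mechanics and nonspreading wave packets for strongly driven Rydberg electrons}, Phys. Rev. Lett. 73 (1994), 1777--1780.

\bibitem{BDZ} A.~Buchleitner, D.~Delande and J.~Zakrzewski, \emph{Non-dispersive wave packets in periodically driven quantum systems}, Phys. Rep. 368 (2002), 409--547.

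\bibitem{CCLR} O.~Costin, R.~D. Costin, J.~L. Lebowitz and A.~Rokhlenko, \emph{Evolution of a model quantum system under time periodic forcing: conditions for complete ionization}, Comm. Math. Phys. 221 (2001), 1--26.

\bibitem{CLS} O.~Costin, J.~L. Lebowitz and C.~Stucchio, \emph{Ionization in a 1-dimensional dipole model}, Rev. Math. Phys. 20 (2008), 835--872.

\bibitem{CLT} O.~Costin, J.~L. Lebowitz and S.~Tanveer, \emph{Ionization of Coulomb systems in $\R^3$ by time periodic forcings of arbitrary size}, Comm. Math. Phys. 296 (2010), 681--738.

\bibitem{DW} A.~R. Dardia, S.~Walker, Y.~Bai, P.~Kousis, A.~S. Landsman and D.~M. Weld, \emph{Experimental observation of strong field stabilization}, arXiv:2606.00242.

\bibitem{FMS} J.~Faupin, J.~S. M\o ller and E.~Skibsted, \emph{Regularity of bound states}, Rev. Math. Phys. 23 (2011), 453--530.

\bibitem{FS} S.~Fournais and E.~Skibsted, \emph{Zero energy asymptotics of the resolvent for a class of slowly decaying potentials}, Math. Z. 248 (2004), 593--633.

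\bibitem{FH} R.~Froese and I.~Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982), 429--447.

\bibitem{GY} S.~Graffi and K.~Yajima, \emph{Exterior complex scaling and the AC-Stark effect in a Coulomb field}, Comm. Math. Phys. 89 (1983), 277--301.

\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators II}, Springer, 1983.

\bibitem{Ka} T.~Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959), 403--425.

\bibitem{Mo} J.~S. M\o ller, \emph{Two-body short-range systems in a time-periodic electric field}, Duke Math. J. 105 (2000), 135--166.

\bibitem{MS} J.~S. M\o ller and E.~Skibsted, \emph{Spectral theory of time-periodic many-body systems}, Adv. Math. 188 (2004), 137--221.

\bibitem{MW} J.~S. M\o ller and M.~Westrich, \emph{Regularity of eigenstates in regular Mourre theory}, J. Funct. Anal. 260 (2011), 852--878.

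\bibitem{PG} M.~Pont and M.~Gavrila, \emph{Stabilization of atomic hydrogen in superintense, high-frequency laser fields of circular polarization}, Phys. Rev. Lett. 65 (1990), 2362--2365.

\bibitem{Si} B.~Simon, \emph{Absence of positive eigenvalues in a class of multiparticle quantum systems}, Math. Ann. 207 (1974), 133--138.

\bibitem{Y82} K.~Yajima, \emph{Resonances for the AC-Stark effect}, Comm. Math. Phys. 87 (1982), 331--352.

\bibitem{Y87} K.~Yajima, \emph{Existence of solutions for Schr\"odinger evolution equations}, Comm. Math. Phys. 110 (1987), 415--426.

\end{thebibliography}

\end{document}
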